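\documentclass[a4paper]{amsart}
\usepackage{amssymb,amsmath}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{prop}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{cor}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{defi}[theorem]{Definition}
\newtheorem{rem}[theorem]{Remark}

\newcommand{\Z}{\mathbb{Z}}
\newcommand{\F}{\mathbb{F}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\Aff}{\mathbb{A}}

\begin{document}

\title[Uniruled Fermat Calabi--Yau varieties]{Uniruled Fermat Calabi--Yau varieties in positive characteristic}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We study for which primes $p\nmid m$ the Calabi--Yau hypersurface $x_1^m+\dots+x_m^m=0$ is uniruled in characteristic $p$. The answer is known to be negative if $p\equiv 1$ modulo $m$, and positive if a power of $p$ is $-1$ modulo $m$. We prove that the hypersurface is uniruled, and in fact rationally chain connected, for every $p\not\equiv1$ outside an explicit list of at most $\log_2(m+1)$ residue classes. The list is empty if $4\nmid m$ and $m+1$ is not a perfect power, so in these degrees the problem is completely solved.
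We also give new unirational parametrizations. For $m$ prime they exist for a set of characteristics whose density tends to $1$ as $m$ grows.
\end{abstract}

\subjclass[2020]{14J32, 14M20, 14G17, 14J70}
\keywords{Calabi--Yau, Fermat hypersurfaces, uniruled varieties, unirational varieties}

\maketitle

\section{Introduction}

A variety $X$ of dimension $n$ is uniruled if it is dominated by a product $Y\times\PP^1$ with $\dim Y=n-1$, and it is unirational if it is dominated by a projective space. Over the complex numbers a smooth projective variety with trivial canonical bundle has neither property. In characteristic $p$ it can have both, because the dominant map may be inseparable. It is therefore natural to ask, for a given Calabi--Yau variety, which of its reductions are uniruled. The basic test case is the Fermat hypersurface
$$X_m:\ \ x_1^m+\dots+x_m^m=0\quad\text{in }\PP^{m-1},\qquad p\nmid m .$$

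Let us recall what is known. Shioda \cite{Sh} discovered that the Fermat surface of degree $p+1$ is unirational. Shioda and Katsura \cite{SK} proved that a Fermat hypersurface of degree $m\geq4$ and of even dimension is unirational if a power of $p$ is congruent to $-1$ modulo $m$; for the odd dimensions see \cite{Sm}. They also proved that for surfaces this condition is necessary. In the other direction, Riedl and Woolf \cite[Section 3.3]{RW} showed that $X_m$ is not uniruled if $p\equiv1$ modulo $m$ (see \cite{PZ} for a general theorem). For all the other $p$ their obstruction vanishes, and $X_m$ has infinite height \cite{GK}. To our knowledge the question was undecided whenever the subgroup
$$H=\langle p\rangle\subset(\Z/m\Z)^*$$
is nontrivial and does not contain $-1$. For example, if $8$ divides $m$, this is the case for all the residue classes except $\pm1$.

Here we show that the condition $-1\in H$ is not the right one in higher dimension: apart from two explicit series of small subgroups, $X_m$ is uniruled as soon as $H\neq\{1\}$. In particular, \emph{if $4\nmid m$ and $m+1$ is not a perfect power, then $X_m$ is uniruled if and only if $p\not\equiv1$ modulo $m$}. These degrees have density $3/4$. In each of the other degrees at most $\log_2(m+1)$ residue classes belong to the two series, and we do not decide these classes.

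The rational curves are the images of lines on a Fermat hypersurface whose degree is a multiple of $m$. Such coverings, with degree $p^\nu+1$, are used in \cite{SK}, and lines are pushed down along them in \cite{SSL}. That the shape of an equation with respect to the powers of $p$ lowers the number of conditions for containing a linear space is also a known principle. It is used in \cite{Sm} and is developed systematically in Cheng's theory of profiles \cite{Ch}; see also \cite{Co}, and \cite{MM} for a similar use of the digits of the degree in counting points. Our contribution is to choose the multiple of $m$ in terms of $H$, and to show that this brings the number of conditions just below the Calabi--Yau threshold.

In Section \ref{sec: lines} we construct chains of lines on the coverings. In Section \ref{sec: H} we choose the multiple of $m$. The main result is Theorem \ref{thm: main}, proved in Section \ref{sec: CY}. In Section \ref{sec: unirational} we give unirational parametrizations when a sum of three powers of $p$ is divisible by $m$. The table below collects what is now known on $X_m$ for $m\geq5$; the first two rows are the earlier results.

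\begin{center}
\renewcommand{\arraystretch}{1.2}
\begin{tabular}{|c|c|c|}\hline
Condition & Property of $X_m$ & Reference\\ \hline
$H=\{1\}$ & not uniruled & \cite{RW}\\ \hline
$-1\in H$ & unirational & \cite{SK}, \cite{Sm}\\ \hline
$H\neq\{1\}$, not exceptional & uniruled & Theorem \ref{thm: main}\\ \hline
$-2\in H$, $m\geq9$ & unirational & Proposition \ref{prop: three powers}\\ \hline
$-1\in H+H$, $m\geq17$ & unirational & Proposition \ref{prop: three powers}\\ \hline
$H$ exceptional & not decided & Definition \ref{defi: exceptional}\\ \hline
\end{tabular}
\end{center}

\section{The coverings $X^n_A$ and their lines}\label{sec: lines}

In this section the degree and the dimension are independent. We work over an algebraically closed field $k$ of characteristic $p$, and we fix $m\geq3$ prime to $p$ and $n\geq2$.

\subsection{The coverings}
For a positive integer $A$ let
$$X^n_A\subset\PP^{n+1}:\quad F(y)=y_1^A+\dots+y_{n+2}^A=0 .$$
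If $p\nmid A$ this is a smooth irreducible variety of dimension $n$. With this notation $X_m=X^{m-2}_m$. If $m$ divides $A$, there is a finite surjective morphism
\begin{equation}\label{eq: covering}
X^n_A\longrightarrow X^n_m,\qquad (y_i)\longmapsto (y_i^{A/m}).
\end{equation}

\begin{defi}
Let $w(A)$ be the number of monomials with nonzero coefficient in $(s+t)^A\in\F_p[s,t]$.
\end{defi}

Clearly $w(pA)=w(A)$. Suppose that $A=\sum_j c_jq_j$, where the $c_j$ are nonnegative integers and the $q_j$ are powers of $p$. Then $(s+t)^A=\prod_j(s^{q_j}+t^{q_j})^{c_j}$, hence
\begin{equation}\label{eq: w}
w(A)\leq\prod_j(c_j+1).
\end{equation}

For $u,v\in k^{n+2}$ we have
\begin{equation}\label{eq: expansion}
F(su+tv)=\sum_{B=0}^A\binom AB F_B(u,v)\,s^{A-B}t^B,\qquad F_B(u,v)=\sum_iu_i^{A-B}v_i^B .
\end{equation}
Let $\mathcal B$ be the set of the $B$ with $0<B<A$ and $p\nmid\binom AB$. It has $w(A)-2$ elements. By \eqref{eq: expansion}, the line through two distinct points $u,v$ of $X^n_A$ lies on $X^n_A$ if $F_B(u,v)=0$ for all $B\in\mathcal B$. Each of these forms has positive degree both in $u$ and in $v$.

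\subsection{Chains of lines}
We adapt to these equations the usual count of chains of lines on a hypersurface of low degree (cf.\ \cite[Section V.4]{Ko}).

\begin{prop}\label{prop: chains}
Suppose that $m$ has a positive multiple $A$ with $w(A)\leq n+1$. Then $X^n_m$ is uniruled, and any two of its points are joined by a chain of at most $n$ rational curves.
\end{prop}

\begin{proof}
Dividing $A$ by a power of $p$ we can assume that $p\nmid A$. Fix $z_0,z_n\in X^n_A$. We look for a point $(z_1,\dots,z_{n-1})$ of $P=(\PP^{n+1})^{n-1}$ such that
\begin{equation}\label{eq: chain}
F(z_j)=0\quad(1\leq j\leq n-1),\qquad F_B(z_{j-1},z_j)=0\quad(1\leq j\leq n,\ B\in\mathcal B).
\end{equation}

We assign each equation to one of the unknown points in which it has positive degree. The equation $F(z_j)=0$ is assigned to $z_j$. For a given $j$ there are $|\mathcal B|\leq n-1$ equations $F_B(z_{j-1},z_j)=0$. We assign at most $j-1$ of them to $z_{j-1}$, and the others, at most $n-j$, to $z_j$. In this way nothing is assigned to $z_0$ or to $z_n$, and the unknown point $z_j$ receives
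$$d_j\leq 1+(n-j)+j=n+1$$
equations.

The equations \eqref{eq: chain} form a section of a direct sum of line bundles on $P$. The Chow ring of $P$ is $\Z[h_1,\dots,h_{n-1}]/(h_1^{n+2},\dots,h_{n-1}^{n+2})$. The top Chern class of the direct sum is a product of linear forms in the $h_j$ with nonnegative coefficients, one for each equation. By the assignment, the monomial $\prod_jh_j^{d_j}$ occurs in this product with a positive coefficient, and it belongs to the monomial basis of the Chow ring. So the top Chern class is nonzero, and the section has a zero.

After deleting repetitions among consecutive points $z_j$, we obtain a chain of at most $n$ lines on $X^n_A$ from $z_0$ to $z_n$. In particular every point of $X^n_A$ lies on a line. So the universal line over the Fano scheme of lines maps onto $X^n_A$, and $X^n_A$ is uniruled (\cite[IV.1.3]{Ko}). Since \eqref{eq: covering} is finite and surjective, $X^n_m$ is uniruled too, and the chains of lines map to the required chains of rational curves.
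\end{proof}

\begin{rem}\label{rem: general type}
Let $m=3^l$ with $l\geq2$, and let $p\equiv4$ or $7$ modulo $9$. Then $H$ consists of the classes congruent to $1$ modulo $3$, so it contains $-2$ but not $-1$. Hence $m$ divides a number $A=q+2$ with $q$ a power of $p$, and $w(A)\leq6$. Thus $X^n_m$ is uniruled for all $n\geq5$, although it is of general type for $m>n+2$.
\end{rem}

\section{The subgroup $H$ and the multiples of $m$}\label{sec: H}

To apply Proposition \ref{prop: chains} to $X_m$ we need a multiple $A$ of $m$ with $w(A)\leq m-1$. If $p>m$, the choice $A=m$ gives $w(A)=m+1$, so two conditions have to be saved. We represent the elements of $H$ by integers between $1$ and $m-1$.

Let $r\in H$, $r>1$, and let $q$ be a power of $p$ congruent to $r$ modulo $m$. Dividing $m$ by $r$ we write
$$m=ar+b,\qquad a\geq1,\quad 0\leq b\leq r-1 .$$
Then $A_r=aq+b$ is a positive multiple of $m$, and \eqref{eq: w} gives
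\begin{equation}\label{eq: saving}
w(A_r)\leq(a+1)(b+1)=m+1-a(r-1-b).
\end{equation}
We will see that some $r\in H$ has $a(r-1-b)\geq2$, except for the following subgroups.

\begin{defi}\label{defi: exceptional}
A subgroup $H$ of $(\Z/m\Z)^*$ is \emph{exceptional} if one of the following holds:
\begin{itemize}
\item[(E1)] $4$ divides $m$ and $H=\{1,\frac m2+1\}$;
\item[(E2)] $m+1=r^l$ for some integers $r,l\geq2$, and $H=\{1,r,\dots,r^{l-1}\}$.
\end{itemize}
\end{defi}

\begin{prop}\label{prop: multiple}
If $H=\langle p\rangle$ is neither trivial nor exceptional, then $m$ has a positive multiple $A$ with $w(A)\leq m-1$.
\end{prop}

\begin{proof}
Suppose that $H\neq\{1\}$ and that there is no such multiple. By \eqref{eq: saving}, every $r\in H$ with $r>1$ satisfies $a(r-1-b)\leq1$. There are two possibilities. If $b=r-1$, then $m+1=(a+1)r$. If $a=1$ and $b=r-2$, then $m=2r-2$. Therefore
\begin{equation}\label{eq: alternative}
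\text{every element of $H$ either divides $m+1$ or is equal to $\tfrac m2+1$.}
\end{equation}

{\it Case 1: $m$ is even and $\frac m2+1\in H$.} All the elements of $H$ are odd, so $4$ divides $m$. No element of $H$ is larger than $\frac m2+1$, by \eqref{eq: alternative}, because a proper divisor of $m+1$ is at most $\frac{m+1}2$. If $r\in H$ and $1<r<\frac m2$, then $H$ contains $r(\frac m2+1)\equiv r+\frac m2$, which is larger than $\frac m2+1$. This is impossible, so $H$ is of type (E1).

{\it Case 2: every element of $H$ divides $m+1$.} Let $r$ be the smallest element of $H$ larger than $1$. For $h\in H$, $h>1$, the integer $(m+1)/h$ is the inverse of $h$. So it belongs to $H$ and is larger than $1$, and therefore
\begin{equation}\label{eq: upper}
h\leq\frac{m+1}r .
\end{equation}
This inequality also holds for $h=1$. Now take any $h\in H$, and let $j\geq0$ be the largest integer with $hr^j<m$. Then $hr^j\in H$, so $hr^{j+1}\leq m+1$ by \eqref{eq: upper}. On the other hand $hr^{j+1}\geq m$, and $hr^{j+1}$ is prime to $m$. Thus $hr^{j+1}=m+1$. For $h=1$ this shows that $m+1=r^l$, with $l\geq2$ since $r<m$. For arbitrary $h$ it then shows that $h$ is a power of $r$. So $H$ is of type (E2).
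\end{proof}

\section{The Calabi--Yau hypersurfaces $X_m$}\label{sec: CY}

We now take $n=m-2$, with $m\geq4$. For the negative part of the criterion we use the following result.

\begin{prop}[{\cite[Section 3.3]{RW}}; see also \cite{PZ}]\label{prop: RW}
Let $X\subset\PP^{m-1}$ be a smooth hypersurface over $\F_p$, defined by a form $f$ of degree $m$. If the coefficient of $(x_1\cdots x_m)^{p-1}$ in $f^{p-1}$ is nonzero, then $X$ is not geometrically uniruled.
\end{prop}

\begin{theorem}\label{thm: main}
Let $m\geq4$ and $p\nmid m$.
\begin{enumerate}
\item If $p\equiv1$ modulo $m$, then $X_m$ is not uniruled.
\item If $p\not\equiv1$ modulo $m$ and $H=\langle p\rangle$ is not exceptional, then $X_m$ is uniruled, and any two of its points are joined by a chain of at most $m-2$ rational curves.
\end{enumerate}
\end{theorem}

\begin{proof}
Part (1) is due to Riedl and Woolf: the coefficient in Proposition \ref{prop: RW} is $(p-1)!/\bigl(\frac{p-1}m!\bigr)^m$, which is prime to $p$. Part (2) follows from Propositions \ref{prop: multiple} and \ref{prop: chains}, since $m-1=n+1$.
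\end{proof}

\begin{cor}\label{cor: iff}
Let $m\geq5$. Suppose that $4\nmid m$ and that $m+1$ is not a perfect power. Then, for every $p\nmid m$, the variety $X_m$ is uniruled in characteristic $p$ if and only if $p\not\equiv1$ modulo $m$.
\end{cor}

\begin{proof}
For these $m$ there are no exceptional subgroups.
\end{proof}

\begin{rem}
Write $m+1=r_0^{l_0}$ with $l_0$ maximal. Every subgroup of type (E2) is contained in $\{1,r_0,\dots,r_0^{l_0-1}\}$, and type (E1) accounts for at most one more class. So at most $l_0\leq\log_2(m+1)$ residue classes are not decided by Theorem \ref{thm: main}. In low degree, the classes with $H\neq\{1\}$ and $-1\notin H$ are the following.
$$
\begin{array}{|c|c|c||c|c|c|}\hline
m&\text{uniruled}&\text{not decided}&m&\text{uniruled}&\text{not decided}\\ \hline
7&&2,4&13&3,9&\\
8&&3,5&14&9,11&\\
9&4,7&&15&7,11,13&2,4,8\\
11&3,4,5,9&&16&3,5,7,11,13&9\\
12&5&7&18&7,13&\\ \hline
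\end{array}
$$
\end{rem}

\begin{rem}
The first members of the two exceptional series behave in opposite ways. For $m=4$ and $p\equiv3$ modulo $4$, which is of type (E1), the Fermat quartic surface is unirational \cite{Sh}. For $m=3$ and $p\equiv2$ modulo $3$, which is of type (E2), $X_3$ is an elliptic curve, so it is not uniruled.
\end{rem}

\section{Unirational parametrizations}\label{sec: unirational}

In characteristic $p$ chains of rational curves do not by themselves give a parametrization, and we do not know whether $X_m$ is unirational in all the cases of Theorem \ref{thm: main}(2). We prove that it is when $A$ can be chosen as a sum of three powers of $p$ and the dimension is not too small. As in the classical constructions (cf.\ \cite{Sm}, \cite{Ch}), we use lines which meet the hypersurface in only one residual point.

Let $A$ be a multiple of $m$ prime to $p$, and let $C\subset\Aff^{n+2}$ be the affine cone over $X^n_A$. It is irreducible, and by \eqref{eq: covering} it suffices to prove that $C$ is unirational. Fix $e$ with $2e\leq n+2$ and $\zeta\in k$ with $\zeta^A=-1$. We use coordinates $a,b\in\Aff^e$ and $z\in\Aff^{n+2-2e}$ given by
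$$y_{2i-1}=a_i+b_i,\qquad y_{2i}=\zeta a_i\quad(1\leq i\leq e),\qquad y_{2e+j}=z_j .$$
Then
\begin{equation}\label{eq: pairs}
F(a,b,z)=\sum_{i=1}^e\bigl((a_i+b_i)^A-a_i^A\bigr)+\sum_jz_j^A .
\end{equation}
We look for directions $u\in\Aff^e$ such that
\begin{equation}\label{eq: linear}
F(a+\lambda u,b,z)=F(a,b,z)+\lambda G,\qquad G\neq0,
\end{equation}
with $G$ independent of $\lambda$. For such a direction the point $\bigl(a-\frac FGu,b,z\bigr)$ lies on $C$, and it equals $(a,b,z)$ if the latter is already on $C$.

\subsection{Two powers of $p$}
We first recover the known case in this notation.

\begin{prop}[\cite{Sh}, \cite{SK}, \cite{Sm}]\label{prop: two powers}
If $-1\in H$, then $X^n_m$ is unirational for all $n\geq2$.
\end{prop}

\begin{proof}
Take $A=1+q$ with $q>1$ a power of $p$, and $e=2$. Put $b_i=\beta_i^q$ and $u=(\beta_2,-\beta_1)$. The first sum in \eqref{eq: pairs} is $\sum_i(a_ib_i^q+a_i^qb_i+b_i^{1+q})$. Since $\sum_iu_i^qb_i=0$, equation \eqref{eq: linear} holds with $G=\beta_2\beta_1^{q^2}-\beta_1\beta_2^{q^2}$. So $(a,\beta,z)\mapsto\bigl(a-\frac FGu,b,z\bigr)$ is a dominant rational map to $C$.
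\end{proof}

\subsection{Three powers of $p$}
Now the direction $u$ has to satisfy several equations. The following lemma controls the locus where they become dependent.

\begin{lemma}\label{lem: rank}
Let $\mu_1,\dots,\mu_r$ be distinct monomials in $d$ variables, and let $\rho<r$. The set of the $(P_1,\dots,P_e)\in(\Aff^d)^e$ for which the matrix $\bigl(\mu_j(P_i)\bigr)$ has rank $\rho$ has dimension at most $e(d-1)+\rho$.
\end{lemma}

\begin{proof}
Consider the pairs $\bigl(c,(P_i)\bigr)$ with $c\in\PP^{r-1}$ and $\sum_jc_j\mu_j(P_i)=0$ for all $i$. For fixed $c$ each $P_i$ lies on a hypersurface, so these pairs form a set of dimension at most $r-1+e(d-1)$. Its fibres over the locus of rank $\rho$ have dimension $r-1-\rho$.
\end{proof}

\begin{prop}\label{prop: three powers}
The hypersurface $X^n_m$ is unirational in each of the following cases:
\begin{itemize}
\item[(a)] $-2\in H$ and $n\geq7$;
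\item[(b)] $1+h+h'\equiv0$ modulo $m$ for some $h,h'\in H$, and $n\geq15$.
\end{itemize}
\end{prop}

\begin{proof}
In case (a) we can assume that $p$ is odd, since otherwise $-1\in H$. Choose a multiple $A=1+q+q'$ of $m$, where $q$ and $q'$ are powers of $p$, with $1=q<q'$ in case (a) and $1<q<q'$ in case (b). In both cases $p\nmid A$. Put
$$(e,e_1,e_2)=(4,2,1)\ \text{ in case (a)},\qquad(e,e_1,e_2)=(8,3,4)\ \text{ in case (b)}.$$
Then $e=e_1+e_2+1$ and $2e<n+2$.

{\it Step 1: the equations of the directions.} For $x,x',x''\in\Aff^e$ let
$$[x,x',x'']=\sum_{i=1}^ex_i\,(x'_i)^q\,(x''_i)^{q'} .$$
This expression is additive in each argument, and the first sum in \eqref{eq: pairs} is $[a+b,a+b,a+b]-[a,a,a]$. Expanding, we find
\begin{align*}
F(a+\lambda u,b,z)-F(a,b,z)={}&\lambda^{q+q'}[b,u,u]+\lambda^{1+q'}[u,b,u]+\lambda^{1+q}[u,u,b]\\
&+\lambda G_0+\lambda^qG_1+\lambda^{q'}G_2,
\end{align*}
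where
\begin{align*}
G_0&=[u,b,a]+[u,a+b,b],\\
G_1&=[b,u,a]+[a+b,u,b],\\
G_2&=[b,a,u]+[a+b,b,u].
\end{align*}
We impose
\begin{equation}\label{eq: I}
[b,u,u]=[u,b,u]=[u,u,b]=0
\end{equation}
and
\begin{equation}\label{eq: II}
\begin{cases}
[2a+b,b,u]=0&\text{in case (a)},\\
[b,u,a]=[a+b,u,b]=[b,a,u]=[a+b,b,u]=0&\text{in case (b)}.
\end{cases}
\end{equation}
In case (a) the bracket is symmetric in its first two arguments. So the first two equations in \eqref{eq: I} coincide, $G_1=G_0$, and \eqref{eq: II} says that $G_2=0$. Thus in both cases \eqref{eq: I} consists of $e_1$ equations and \eqref{eq: II} of $e_2$ equations. They imply the identity in \eqref{eq: linear}, with $G=2G_0$ in case (a) and $G=G_0$ in case (b).

{\it Step 2: the equations are linear after a Frobenius substitution.} Put $u_i=v_i^{(q')^2}$ and $b_i=\beta_i^{q'}$. After extracting a root of order a power of $p$, each equation in \eqref{eq: I} becomes $\sum_i\mu(v_i)\beta_i=0$. Here $\mu$ is a monomial in one variable $v$; in terms of $u=v^{(q')^2}$ it is respectively
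$$u^{(q+q')/q'},\qquad u^{(1+q')/(qq')},\qquad u^{(1+q)/(q')^2}.$$
This list contains $e_1$ distinct monomials.

In the same way each equation in \eqref{eq: II} becomes an affine linear equation in $a$, with coefficients polynomial in $(v,\beta)$, whose linear part is $\sum_i\nu(v_i,\beta_i)a_i$. In case (a), after dividing by $2$, we have $\nu=u^{q'}b$. In case (b) the monomials $\nu$ are
$$(u^qb)^{1/q'},\qquad u^qb^{q'},\qquad(u^{q'}b)^{1/q},\qquad u^{q'}b^q,$$
which are distinct because the exponents of $b$ are distinct. Finally
\begin{equation}\label{eq: G0}
G_0=\Bigl(\sum_i\nu_0(v_i,\beta_i)a_i\Bigr)^{q'}+(\text{terms of degree at most $q$ in $a$}),\qquad\nu_0=(ub^q)^{1/q'} .
\end{equation}
The exponent of $u$ in $\nu_0$ is smaller than in each $\nu$, so $\nu_0$ is different from all of them.

{\it Step 3: a rational variety of directions.} Let $T$ be the set of the $(v,\beta,a)\in\Aff^{3e}$, with $v\neq0$, which satisfy \eqref{eq: I} and \eqref{eq: II}. For fixed $(\beta,a)$ these are $e-1$ homogeneous equations of positive degree in the $e$ coordinates of $v$. Hence the projection $T\to\Aff^{2e}$, $(v,\beta,a)\mapsto(a,b)$, is surjective.

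Let $T^0\subset T$ be the open subset where the matrices $\bigl(\mu(v_i)\bigr)$ and $\bigl(\nu(v_i,\beta_i)\bigr)$ have ranks $e_1$ and $e_2$. We bound its complement by Lemma \ref{lem: rank}.
\begin{itemize}
\item Where the first matrix has rank $\rho<e_1$, the point $v$ depends on at most $\rho$ parameters, $\beta$ on $e-\rho$, and $a$ on at most $e$.
\item Where the second matrix has rank $\rho<e_2$, the pair $(v,\beta)$ depends on at most $e+\rho$ parameters, and $a$ on at most $e-\rho$.
\end{itemize}
So $T\setminus T^0$ has dimension at most $2e$. It is stable under the scaling of $v$, so its image in $\Aff^{2e}$ has dimension at most $2e-1$. Therefore $T^0$ dominates $\Aff^{2e}$, and in particular it is not empty.

By Step 2, the image $B^0$ of $T^0$ in the space of the pairs $(v,\beta)$ is an open subset of a vector bundle of rank $e-e_1$ over an open subset of $\Aff^e$. Moreover $T^0\to B^0$ is a Zariski locally trivial bundle of affine spaces. Thus $T^0$ is irreducible and rational, and $\dim B^0=2e-e_1=e+e_2+1$.

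{\it Step 4: the function $G$ does not vanish identically on $T^0$.} Add to the matrix $\bigl(\nu(v_i,\beta_i)\bigr)$ the row $\bigl(\nu_0(v_i,\beta_i)\bigr)$. By Lemma \ref{lem: rank}, the rank remains equal to $e_2$ only on a set of dimension at most $e+e_2<\dim B^0$. So there is a point of $B^0$ whose fibre in $T^0$ contains a line on which $\sum_i\nu_0(v_i,\beta_i)a_i$ is not constant. By \eqref{eq: G0}, the restriction of $G$ to this line has degree $q'$, so it is not zero.

{\it Step 5: the parametrization.} Let $T^1\subset T^0$ be the dense open subset where $G\neq0$. It is rational, and its image contains a nonempty open subset $U$ of $\Aff^{2e}$. By Step 1 we have a morphism
$$T^1\times\Aff^{n+2-2e}\longrightarrow C,\qquad(v,\beta,a,z)\longmapsto\Bigl(a-\frac{F(a,b,z)}G\,u,\ b,\ z\Bigr).$$
Its image contains all the points $(a,b,z)$ of $C$ with $(a,b)\in U$. These points form an open subset of $C$, which is not empty because there is at least one coordinate $z_j$. Hence the morphism is dominant, and $C$ is unirational.
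\end{proof}

\begin{cor}
For $m=9$ and for $m=11$, the variety $X_m$ is unirational if and only if $p\not\equiv1$ modulo $m$.
\end{cor}

\begin{proof}
The only nontrivial subgroups which do not contain $-1$ are $\{1,4,7\}$ for $m=9$ and $\{1,3,4,5,9\}$ for $m=11$. Both contain $-2$. We conclude by Propositions \ref{prop: two powers} and \ref{prop: three powers}(a) and by Theorem \ref{thm: main}(1).
\end{proof}

\subsection{The hypersurfaces of prime degree}
If $m$ is prime, the congruence in Proposition \ref{prop: three powers}(b) holds for most characteristics.

\begin{cor}\label{cor: prime}
Let $m$ be an odd prime, and let $f$ be the order of $p$ modulo $m$. Suppose that $f$ is even, or divisible by $3$, or at least $m^{3/4}$. Then $X^n_m$ is unirational for all $n\geq15$. In particular $X_m$ is unirational if $m\geq17$.
\end{cor}

\begin{proof}
If $f$ is even then $-1\in H$. If $3$ divides $f$, an element $h\in H$ of order $3$ satisfies $1+h+h^2=0$ in $\F_m$. In the remaining case $f\geq5$, so $m\geq11$, and $H$ is the group of the $g$-th powers in $\F_m^*$, with $g=(m-1)/f\leq m^{1/4}$. The Fermat curve of degree $g$ has at most $3g$ points with a zero coordinate. By the Weil bound, the number of its other $\F_m$-points is at least
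$$m+1-(g-1)(g-2)\sqrt m-3g\ \geq\ 1+(3g-2)\sqrt m-3g\ >\ 0 .$$
Such a point gives $h,h'\in H$ with $1+h+h'=0$. Now we apply Propositions \ref{prop: two powers} and \ref{prop: three powers}(b).
\end{proof}

\begin{rem}
At most $m^{3/4}\tau(m-1)$ classes modulo a prime $m$ have order less than $m^{3/4}$, where $\tau$ is the number of divisors. So the primes $p$ for which $X_m$ is unirational have density $1-O_\varepsilon(m^{-1/4+\varepsilon})$. For $m\equiv3$ modulo $4$, the condition $-1\in H$ accounts for density $1/2$ only.
\end{rem}

\end{document}
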